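\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\C{\mathbf C}
\def\S{\mathbf S}
\def\SU{{\rm SU}(2,1)}
\def\PU{{\rm PU}(2,1)}
\def\g{\mathfrak g}
\def\eps{\varepsilon}
\def\Hom{{\rm Hom}}

\begin{document}
\title[Spherical CR structures on random 3-manifolds]{On the spherical CR structures and Burns-Epstein invariants of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random closed 3-manifold, in the sense of Dunfield and Thurston, admits a spherical CR structure with probability tending to one. The Burns-Epstein invariant of the structure, modulo an integer, can be placed in any prescribed interval. The holonomy representations are obtained from representations of Seifert fibered homology spheres by means of the dynamics of the mapping class group near the trivial representation.
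\end{abstract}
\maketitle

\section{Introduction}

A spherical CR structure on a 3-manifold is an atlas of charts in $\S^3\subset\C^2$ with transition maps in $\PU$. Burns and Epstein \cite{be1} attach a real number $\mu$ to such a structure when its holomorphic tangent bundle is trivial, and in \cite{be2} they ask how $\mu$ is related to the developing map. Khoi \cite{khoi} showed that, modulo an integer, $\mu$ is minus the Chern-Simons invariant of the holonomy, and he computed the latter for Seifert fibered homology spheres. This lists the values that $\mu$ could take. As he points out, it does not say whether the structures exist.

Existence is the basic problem of the subject. Goldman \cite{go} excluded the Euclidean and Sol manifolds, and Kamishima and Tsuboi \cite{kt} classified the circle-invariant structures. Closed hyperbolic examples were found by Schwartz \cite{sch}. The published families of hyperbolic examples come from particular discrete groups and from Dehn filling; see Acosta \cite{ac}, and Ma and Xie \cite{mx} for a recent account. They give no indication of whether a typical 3-manifold is spherical CR. We show that it is, in the standard model of a typical 3-manifold.

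Let $H$ be a handlebody of genus $g\ge2$ with boundary $\Sigma$. For a mapping class $\phi$ of $\Sigma$ let $M_\phi=H\cup_\phi(-H)$. Fix a finitely supported probability measure on the mapping class group whose support generates it as a semigroup, and let $\phi_1,\phi_2,\dots$ be independent samples. The \emph{random 3-manifold} of Dunfield and Thurston \cite{dt} is $M_n=M_{\phi_1\cdots\phi_n}$. It is hyperbolic with probability tending to one \cite{ma}.

\begin{theorem}\label{main}
Let $I\subset\R/\Z$ be a nonempty open interval. With probability tending to $1$ as $n\to\infty$, the manifold $M_n$ has a spherical CR structure which induces its orientation, has trivial holomorphic tangent bundle and dense holonomy, and satisfies $\mu\in I \bmod\Z$.
\end{theorem}

In particular, the number of inequivalent spherical CR structures on $M_n$ tends to infinity in probability.

The first difficulty is that $\pi_1M_n$ has no evident interesting representation in $\PU$. We view a representation as an orbit of the sequence $\phi_i$ in the representation variety of $\Sigma$. The trivial representation is a hyperbolic fixed point of this random dynamical system. We find orbits which stay near it except during one short excursion, where they imitate a representation of a Seifert fibered homology sphere. Their Chern-Simons invariants are then close to the values given by Khoi's formula.

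To pass from representations to structures we need a realization theorem for dense representations (Theorem \ref{real}), in the spirit of the theorem of Gallo, Kapovich and Marden \cite{gkm} for surfaces. We prove it in full as a tool and make no claim of priority for it; the result of this paper is Theorem \ref{main}. The proof uses folded and wrinkled maps \cite{el,em}, a move of Montesinos \cite{mo}, and necklaces of reflections like those of Gromov, Lawson and Thurston \cite{glt}. The plan of reducing to finitely many holes and filling them with a piece that reproduces itself is borrowed from Borman, Eliashberg and Murphy \cite{bem}.

Section 2 collects the tools. In section 3 we bring holes to normal forms, in section 4 we construct structures on circle bundles, and in section 5 we use these to fill the holes. Section 6 treats representations of random 3-manifolds and the variation of their Chern-Simons invariants. In section 7 we apply it to the spheres $\Sigma(2,3,r)$ and prove Theorem \ref{main}.

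\section{Preliminaries}

Write $G=\PU$, with Lie algebra $\g$ and universal cover $\tilde G$. A representation in $\tilde G$ is called \emph{dense} if its image in $G$ is dense. Density is an open condition on finitely generated groups \cite{bg}.

Let $Y$ be an oriented 3-manifold with a flat $\S^3$-bundle with group $G$. A \emph{structure} on $Y$ is a section which, in flat trivializations, is an orientation preserving local diffeomorphism. This is a spherical CR structure with the given holonomy. Structures on compact pieces are always defined slightly beyond the boundary, and the pieces may have corners. Being a structure is a $C^1$-open condition. Hence we have the usual \emph{stability}: a small deformation of the holonomy, and a compatible $C^1$-small deformation of the structure near a compact subset, extend to a deformation of the whole structure.

If the holonomy lifts to $\rho:\pi_1M\to\tilde G$, with $M$ closed, the flat bundle is topologically trivial because $\tilde G$ is 2-connected. The null line bundle defined by a structure projects isomorphically to a negative line subbundle of the flat $\C^{2,1}$-bundle, so it is trivial. The holomorphic tangent bundle and the CR structure bundle are then trivial too. This is all that is used in the proof of \cite[Proposition 3.1]{khoi}, which gives
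\begin{equation}\label{mucs}
\mu(M)\equiv-cs(\rho)\mod\Z .
\end{equation}

A \emph{formal structure} is a section together with an orientation preserving isomorphism from $TY$ to the vertical tangent bundle along the section. Formal structures are the sections of a bundle whose fiber is homotopy equivalent to $\S^3\times{\rm SO}(3)$. This fiber is connected, with $\pi_1=\Z/2$ and $\pi_2=0$. A \emph{hole} is a closed ball with a structure given only near its boundary. Every hole has a formal filling, since $\pi_2=0$.

\begin{lemma}\label{one}
Let $Y$ be compact and connected, with a formal structure which is genuine near $\partial Y$.

a) $Y$ has a structure with one hole which agrees with the given one near $\partial Y$.

b) Let $V\subset Y$ be obtained from a ball, or from a collar of a subsurface of $\partial Y$, by adding 1-handles, and let $Y-V$ be connected. Suppose $V$ has a structure for the same flat bundle, compatible with the one near $\partial Y$. After twisting the embeddings of the 1-handles, the structure in a) can be chosen to extend that of $V$.
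\end{lemma}
\begin{proof}
Along the core of a 1-handle, two formal structures differ by an element of $\Z/2$, and a full twist of the handle changes this element. So we may assume that the formal structure is genuine near $V\cup\partial Y$. Add to this set a 2-complex so that the complement is an open ball, and apply the Smale-Hirsch theorem cell by cell.
\end{proof}

We use two theorems on maps from a 3-manifold $B$ to $\S^3$.

\emph{Folding} (\cite[Theorem 2.2]{el}; see also \cite{an}). Let $S\subset B$ be a closed surface and $C\subset B$ a closed set such that every component of $B-C$ meets $S$. A formal map folded along $S$, which is genuine near $C$, is homotopic relative to $C$ to a genuine map whose only singularity is a fold along $S$.

\emph{Wrinkling} \cite{em}. A formal immersion of $B$, genuine near $\partial B$, is homotopic relative to $\partial B$ to a map which is an immersion outside finitely many disjoint wrinkles. Near a wrinkle the map is equivalent to
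$$w(y,z)=(y,\,z^3+3(|y|^2-1)z),\qquad (y,z)\in\R^2\times\R,$$
near the unit ball.

A \emph{bump} on $Y$ is a ball with a structure, attached to $Y$ from outside along a disc of $\partial Y$, the two structures fitting together along the disc. Its developing map need not be injective.

\begin{lemma}\label{bump}
Suppose that a hole $B\subset Y$ meets $\partial Y$ in a disc, and let $\Delta$ be a smaller disc inside it. There is a bump $N$ on $\Delta$ such that $Y\cup N$ has a structure without this hole, equal to the given one outside $B\cup N$ and near $\partial(Y\cup N)$.
\end{lemma}
\begin{proof}
Add a collar $\partial B\times[0,2\eps]$ to $B$. Map its first half by the given developing map and its second half by the same map run backwards, with a fold along $\partial B\times\{\eps\}$. Extend formally over $B$. Apply the folding theorem relative to the outer boundary and to the part of the collar which lies outside a slightly smaller disc than $\Delta$. The second half of the collar becomes an immersed outward collar of $\partial B$. The rest becomes an immersed ball bounded by the far end of that collar. Away from $\Delta$ both are unchanged, so there we can cut the collar back to $\partial B$. What remains of it is $N$.
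\end{proof}

Any hole can be made to reach a given disc of $\partial Y$ by adding a thin finger to it.

Identify $\S^3-\{\infty\}$ with the Heisenberg group, with coordinates $(x,y,t)$. Let $\tau_x$ be the left translations along the $x$-axis and $\delta_\eps$ the dilations. Every point is uniquely $\tau_xp$ with $p$ in the plane $\{x=0\}$. Let $\sigma$ be the unit disc of this plane. A \emph{frame} along an immersed Legendrian curve $\gamma$ is a path $u(x)\in G$ which takes the origin to $\gamma(x)$ and $\partial_x$ to $\gamma'(x)$. The stabilizer of $\partial_x$ is contractible, so frames exist along closed curves, and along arcs with prescribed values near the ends.

\begin{lemma}\label{tube}
Let $u$ be a frame along a compact Legendrian curve. Put $\psi_\eps(\tau_xp)=u(\eps x)\delta_\eps p$ and $u_i=u(\eps i)\delta_\eps$. As $\eps\to0$, the maps $u_i^{-1}\psi_\eps\tau_i$ converge smoothly on compact sets to the identity, uniformly in $i$.
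\end{lemma}
\begin{proof}
The map is $\tau_xp\mapsto v(x)p$, where $v(0)=1$ and $v^{-1}v'=\eps\,{\rm Ad}(\delta_\eps^{-1})(u^{-1}u')$. Now $u^{-1}u'$ is the generator $X$ of $\tau_x$ plus a vector field vanishing at the origin. The operator ${\rm Ad}(\delta_\eps^{-1})$ multiplies $X$ by $\eps^{-1}$ and is bounded on the fields in $\g$ which vanish at the origin. Thus $v^{-1}v'\to X$ smoothly.
\end{proof}

We call the image of $\bigcup_x\tau_x\sigma$ under $\psi_\eps$ a \emph{thin tube}. After a $C^1$-small change we may assume that $\psi_\eps\tau_i=u_i$ near $\sigma$ for every integer $i$.

\section{Normal forms of holes}

We allow for a moment structures which are \emph{branched} along a link. Near a component of order $m$, such a structure is an $m$-fold cyclic branched cover of a solid torus with a structure. By composing with a diffeomorphism of this solid torus, we can make the image of the branch curve Legendrian.

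Let $E$ be a disc which develops injectively. Cut along $E$, cut a copy of $\S^3$ along the image of $E$, and glue crosswise. We call this inserting a \emph{bubble}. It does not change the manifold, and it raises the order along $\partial E$ by one.

\begin{lemma}\label{branch}
Every hole can be filled by a structure branched, with order $2$, along circles which bound disjoint, injectively developed discs inside the hole.
\end{lemma}
\begin{proof}
Fill the hole by a wrinkled map. In a wrinkle, $w$ reverses orientation exactly inside the unit ball, and maps the closed ball homeomorphically onto a lens $\Lambda$. Replace this ball by the ball $\S^3-{\rm int}\,\Lambda$, mapped by inclusion. The folds along the two open hemispheres disappear. Near the equator, every point off the image of the equator now has two preimages. So the map is a connected double cover there, branched along the equator. A hemisphere is the required disc.
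\end{proof}

\begin{lemma}\label{univ}
There is a finite list of holes, each with a fixed collar, such that every hole can be filled by a structure with finitely many holes from the list.
\end{lemma}
\begin{proof}
Apply Lemma \ref{branch} and insert a bubble along each disc, so that all orders become $3$. Make the branch curves Legendrian, and remove the triple covers of thin tubes around them.

The loop of frames along $\partial\sigma$ is nontrivial in $\pi_1{\rm SO}(3)$, and so is its triple. By the Smale-Hirsch theorem, the triple cover of a collar of $\partial\sigma$ therefore extends to an immersed disc $D$. Fix $D$. In each removed solid torus insert a meridian disc developed as $u_iD$ at each integer $i$. This cuts the solid torus into holes.

By Lemma \ref{tube}, each of these holes is as $C^1$-close as we wish, up to $G$, to one of three fixed holes. The three correspond to the relative positions of the two end discs under the deck group. Interpolating in a collar, we shrink each hole to one which is exactly a fixed hole with a fixed collar.
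\end{proof}

\section{Spherical CR structures on circle bundles}

All circle bundles below are oriented and have oriented connected bases.

\begin{lemma}\label{neck}
Let $\gamma$ be a Legendrian core of a solid torus with a structure of trivial holonomy. There are a tubular neighborhood $\nu$ of $\gamma$ and a structure on a compact circle bundle $Q$, with base of positive genus, such that $\partial Q$ consists of four copies of $\partial\nu$. Near each of them $Q$ lies on the side of $\nu$, and the fiber is the meridian of $\nu$.
\end{lemma}
\begin{proof}
The $x$-axis, with $\infty$, bounds a real hyperbolic plane, which we view as the upper half plane. Its complement in $\S^3$ is an ${\rm SO}(2,1)$-equivariant circle bundle over this plane, and the fibers are meridians of the axis. Let $C_i$ be the semicircle with center $i\in\Z$ and radius $1/\sqrt2$. Consecutive ones are orthogonal. The reflection in $C_i$ extends to a complex reflection $R_i\in G$ of order two, which reverses the fibers. Let $X$ be the part of the bundle over the region between the $C_i$ and the horocycle of height $1$. Its boundary consists of one face over each $C_i$ and a cylinder around the axis.

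Parametrize $\gamma$ by $\R/\Z$, and take $\eps=1/q$ in Lemma \ref{tube}, with $q$ large and even. Then $\psi_\eps$ immerses $X/\tau_q$ and takes the cylinder to the boundary of a tubular neighborhood $\nu$ of $\gamma$. For even $i$ put $R_i'=u_iR_0u_i^{-1}$. For odd $i$ let $R_i'$ be the reflection whose polar vector is orthogonal to those of $R'_{i-1}$ and $R'_{i+1}$. Then consecutive $R_i'$ commute, and $u_i^{-1}R'_{i+j}u_i$ is close to $R_j$ for $|j|\le2$.

Change $\psi_\eps$ slightly so that $\psi_\eps R_i=R_i'\psi_\eps$ near the $i$-th face. To do this, first replace it near each corner by a nearby element of $G$ which conjugates the two commuting reflections correctly. Then replace it near each face by the midpoint of $\psi_\eps$ and $R_i'\psi_\eps R_i$ in an $R_i'$-invariant metric, and cut off. The result is still an immersion, and the $R_i$ preserve the induced structure near the faces.

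Take four copies of $X/\tau_q$, indexed by $(\Z/2)^2$. Glue them by the $R_i$, the even faces according to the first generator and the odd faces according to the second. Four copies fit around each corner. This gives $Q$, whose base has genus $(q-2)/2$.
\end{proof}

Consider the double cover $\S^3\to\S^3$ branched along the circle $\{z_2=0\}$. Let $K_0$ be the branch circle upstairs, and let $U$ be the preimage of $\{|z_1|\le1/2\}$. Write $T=\partial U=s\times\R/\Z$, where $s$ is a meridian of $U$ and the second factor $f$ is a meridian of $K_0$. The curve $f$ develops onto a circle traversed twice. Hence the loop of frames along $f$ is null-homotopic.

\begin{lemma}\label{bundle}
For every bump $N$ on $U$ there is a structure on a closed circle bundle $Z$ which contains $U\cup N$, with $U$ a union of fibers and $f$ a fiber.
\end{lemma}
\begin{proof}
In the double cover, place $N$ inside a small ball adjacent to $U$. The rest of this ball is a hole. Fill it by Lemma \ref{branch}. We obtain a map $\S^3\to\S^3$, branched along $K_0$ and along circles $K_1,\dots,K_m$ which bound disjoint discs missing $U\cup N\cup K_0$.

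Join each $K_i$ to $K_0$ by an arc which develops injectively. Choose the arcs disjoint, and with interiors missing $U\cup N$, the branch link and the discs. Insert a bubble along a thin disc which follows each arc except for a short segment at either end. The new branch circles again bound disjoint discs, and the short segments connect all the branch circles in a tree.

Consider a short segment $\alpha$. At each end, its image has a second lift starting at the same branch point. One of these lifts is short, and the other lies in the bubble. A regular neighborhood of the three lifts is a ball, disjoint from $U\cup N$ and from the balls of the other segments. On it the map is equivalent to $(z,t)\mapsto(z^3-3z,t)$ on a disc times an interval, with $\alpha=[-1,1]\times\{0\}$. Replace this by
$$(z,t)\mapsto(z^3-3e^{2\pi i\theta(t)}z,\,t),$$
where $\theta$ goes from $0$ to $1$, cut off for large $|z|$. This is the move of Montesinos \cite{mo}. It inserts a half twist between the two branch arcs, so it changes the branch link by a band sum along $\alpha$. A band sum with the boundary of a disc that misses the band and the rest of the link is an isotopy. After all the moves, the branch set is therefore a single knot $K$ of order $2$, isotopic to $K_0$ in the complement of $U$.

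Make $K$ Legendrian and apply Lemma \ref{neck} to its image. We need a double cover of $Q$ which restricts on each boundary torus to the double cover given by the neighborhood of $K$. The only obstruction is the total monodromy, in $\Z/2$, along the boundary of a section. It vanishes after we pass to a connected double cover of the base which is trivial over the boundary. To each boundary torus of the resulting bundle attach a copy of the exterior of $K$. This exterior is a solid torus containing $U\cup N$, it is fibered by circles parallel to the meridian of $K$, and $U$ is a neighborhood of its core.
\end{proof}

\begin{prop}\label{prod}
Let $N_1,\dots,N_m$ be bumps on $U$, attached along disjoint discs in $s\times(\frac14,\frac34)$. There are a compact connected surface $F$ with $\partial F=s$ and a structure on $F\times\R/\Z$ with boundary $T$, lying on the side opposite to $U$. It contains all the $N_j$ inside $F\times(\frac14,\frac34)$.
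\end{prop}
\begin{proof}
We first need bundles with which to correct an Euler number. Consider the ideal boundaries of the quotients of the ball by $\C$-Fuchsian and $\R$-Fuchsian groups of genus $k$ \cite{bs}. They are circle bundles with Euler numbers $1-k$ and $2k-2$, the self-intersection numbers of the totally geodesic surface. Their fiberwise double covers, with $k$ odd in the first case, give bundles $Z_-$ and $Z_+$ with all negative and all positive Euler numbers. These contain fibered solid tori $U_-$ and $U_+$ which do not depend on $k$, namely the parts over a fixed small disc. Their fibers develop onto circles traversed twice.

Let $P$ be a planar surface with four boundary circles. Give $P\times\S^1$ a structure with trivial holonomy near its boundary, as follows. Near the first torus use the outer side of $T$. Near the others use the inner sides of $\partial U$, $\partial U_-$ and $\partial U_+$. In each case $\S^1$ goes to the fiber and $\partial P$ to a meridian, oriented so as to preserve the orientation.

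In the product trivialization, the formal structure is null-homotopic on each boundary torus. Indeed, along a fiber the loop of frames is a double, and along a circle of $\partial P$ the loops of frames are nontrivial in both the source and the target. So the formal structure extends over $P\times\S^1$. The same holds after we remove the $N_j$, placed next to the first torus.

By Lemmas \ref{one} and \ref{bump}, we get a genuine structure containing the $N_j$, at the price of one bump $N$ on the second torus. Take $Z$ from Lemma \ref{bundle}, and attach $Z-(U\cup N)$, $Z_--U_-$ and $Z_+-U_+$. The result is a circle bundle with boundary $T$. Its Euler number relative to $s$ is $e(Z)+e(Z_-)+e(Z_+)$, and we choose $Z_\pm$ so that this is zero. The bundle is then a product. The $N_j$ are balls attached along discs, so we can isotope the product structure to put them where required.
\end{proof}

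The fiber $f$ has trivial holonomy. So the developing map of the infinite cyclic cover $F\times\R$ is periodic.

\section{Filling the holes}

\begin{define}
A \emph{port} is a boundary disc near which the developing map is a standard chart around $h\sigma$, for some $h\in G$. We call $h$ its \emph{position}. A \emph{block} is a ball, with a structure near its boundary, and two ports. The \emph{entrance} has position $1$ and is crossed inwards by $\partial_x$, and the \emph{exit} is crossed outwards.
\end{define}

We fix finitely many \emph{standard blocks}. The first is the cylinder from $\sigma$ to $\tau_1\sigma$. The second is a truncated cone from $\sigma$ to $\tau_1\delta_{1/2}\sigma$, and the third is the second traversed backwards. Infinitely many copies of the second block, put end to end, form a cone around a segment of the $x$-axis.

The remaining standard blocks are the holes of Lemma \ref{univ}, each enlarged inside its collar so as to have two small ports. We leave room in the collar for a neighborhood of such a cone beyond each port.

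\begin{prop}\label{head}
There are a handlebody $V$, a representation $\rho_V:\pi_1V\to G$, a compact neighborhood $\mathcal K$ of $1$ in $G$ and $\eps>0$ with the following property. For every $\rho'$ close to $\rho_V$ there are structures $V(h)$, $h\in\mathcal K$, on $V$, with holonomy $\rho'$ and with a port at position $h$. If $B$ is a block within $C^1$-distance $\eps$ of a standard one, attached to this port by its entrance, then $V(h)\cup B$ has a structure such that:

1. it has no hole, and it has the given holonomy and the given germ along the boundary;

2. it contains a copy of some $V(h')$, $h'\in\mathcal K$, which meets the boundary only in its port, and this port is the exit of $B$.
\end{prop}
\begin{proof}
\emph{Step 1. The part which does not involve $F$.} Let $A=s\times[-\frac14,\frac14]\subset T$. Start with a thin collar of $A$ in $U$. Attach immersed 1-handles, away from $A$, so that the holonomy $\rho_0$ of the resulting handlebody is dense. Attach also a finger which ends in a port at position $1$. By deforming the finger we get a continuous family $V_0(h)$, for $h$ in a compact neighborhood $\mathcal K$ of $1$.

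Fix $h\in\mathcal K$ and a standard block $B$ with exit at position $k$, and put $Y=V_0(h)\cup B$. Change the germ along the boundary of $Y$ by replacing $A$ with the longer immersed annulus
$$A^+=s\times[-\tfrac54,\tfrac54].$$
The germs along the two boundary circles are the same as before. The loop of frames along $f$ is null-homotopic, so the new boundary data still extend to a formal structure. Call the result $Y^+$.

By density, there is $\gamma\in\pi_1V_0$ with $h'=\rho_0(\gamma)hk\in{\rm int}\,\mathcal K$. Embed a smaller parallel copy of $V_0$ in $Y^+$. Its annulus is the middle part $A$ of $A^+$, and its finger runs along $\gamma$ before it ends at the exit of $B$. Then $V_0(h')$ is a structure on this copy for the flat bundle of $Y^+$. By Lemma \ref{one}, it extends to a structure on $Y^+$ with one hole. Extend the hole by a finger to a fixed disc $\Delta\subset s\times(\frac14,\frac34)\subset A^+$.

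When $h$ and $B$ vary slightly, we keep $\gamma$ and let $h'$ vary. The prescribed data change only away from the hole and from $A^+$. By stability, the same hole serves for all these nearby parameters. Since $\mathcal K$ is compact, there is $\eps>0$ such that finitely many holes serve for all $h\in\mathcal K$ and all blocks within $\eps$ of a standard one.

\emph{Step 2. Removing these holes.} Choose disjoint discs in $\Delta$, one for each of the finitely many holes. Lemma \ref{bump} trades the $j$-th hole for a bump $N_j$ on the $j$-th disc. Only now do we choose $F$, by applying Proposition \ref{prod} to these bumps. Put
$$V(h)=V_0(h)\cup_A\big(F\times[-\tfrac14,\tfrac14]\big).$$
This is a handlebody, since it is $F\times[-\frac14,\frac14]$ with a collar and 1-handles attached. Let $\rho_V$ be its holonomy. If $(h,B)$ is served by the $j$-th hole, form
$$W=(Y^+\cup N_j)\ \cup\ \big(F\times[-\tfrac54,\tfrac54]-N_j\big).$$
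This is a structure without holes on a manifold diffeomorphic to $V(h)\cup B$. By periodicity, $F\times\{\pm\frac54\}$ develops in the same way as $F\times\{\pm\frac14\}$. So $W$ satisfies 1. The bump $N_j$ misses $F\times[-\frac14,\frac14]$, and the union of this slab with the copy of $V_0(h')$ is a copy of $V(h')$. So $W$ satisfies 2.

\emph{Step 3. Changing the holonomy.} For $\rho'$ near $\rho_V$, deform the family $V(h)$ to have holonomy $\rho'$, keeping the port at position $h$. The inclusion of $V(h')$ in $W$ induces the identity of $\pi_1V$, up to conjugation, and the new value $h'=\rho'(\gamma)hk$ stays in ${\rm int}\,\mathcal K$. By stability we can deform $W$ so that 1 and 2 remain true. This can be done uniformly, by compactness.
\end{proof}

\begin{theorem}\label{real}
Let $M$ be a closed connected oriented 3-manifold. Every dense representation $\rho:\pi_1M\to\tilde G$ projects to the holonomy of a spherical CR structure inducing the orientation of $M$.
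\end{theorem}
\begin{proof}
The flat bundle and $TM$ are trivial, so there is a formal structure. The group $\pi_1V$ is free and $\rho$ is dense. Hence we can embed $V$ in $M$ so that the induced holonomy $\rho'$ is as close to $\rho_V$ as we wish. Give $V$ the structure $V(1)$, extended over a neighborhood of a cone beyond its port. By Lemmas \ref{one} and \ref{univ}, this extends to a structure on $M$ whose holes are finitely many standard blocks, with disjoint cones beyond their ports.

Order the holes. Join the tip of the cone of $V$ to the tip of the entrance cone of the first hole, the exit cone of the first hole to the entrance cone of the second, and so on. Use disjoint Legendrian arcs which continue the axes of the cones and otherwise miss $V$, the holes and the cones. Parametrize them by intervals of integer length, and choose frames which extend the standard frames along the axes.

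Cut each cone after $l$ blocks, and connect the cut ends by thin tubes of scale $2^{-l}$ along the axes and the arcs. By Lemma \ref{tube}, for large $l$ these tubes are chains of blocks within $\eps$ of the standard cylinder. We have obtained an embedded chain
$$V(1)\cup B_1\cup\dots\cup B_m\subset M$$
which contains all the holes.

Apply Proposition \ref{head} to $V(1)\cup B_1$. The new structure has no hole in $B_1$, and it contains a copy of some $V(h')$ attached to $B_2\cup\dots\cup B_m$. After $m$ such steps no hole is left.
\end{proof}

\section{Representations of random 3-manifolds}

Choose standard generators $a_i,b_i$ of $\pi_1\Sigma$ such that the $a_i$ bound discs in $H$. Inside $\tilde G^{2g}$ we have
$$L=\Hom(\pi_1H,\tilde G)=\{a_i=1\}\ \subset\ \mathcal R=\Hom(\pi_1\Sigma,\tilde G).$$
Lift each mapping class that we use to an automorphism of the free group on the $a_i,b_i$. It acts on $\tilde G^{2g}$ by a diffeomorphism which preserves $\mathcal R$ and fixes the trivial representation $\mathbf 1$. The derivative at $\mathbf 1$ is the symplectic action on $H^1(\Sigma;\R)$, tensored with the identity of $\g$. The action on conjugation invariant subsets of $\mathcal R$ does not depend on the lift, and
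$$\Hom(\pi_1M_\phi,\tilde G)=L\cap\phi L .$$

Use exponential coordinates $(a,b)\in\g^g\times\g^g$ near $\mathbf 1$. Call $\phi$ \emph{$(r,C)$-good} if $\phi L$ contains the graph $b=\beta(a)$, $|a|\le r$, of a smooth $C$-Lipschitz map with $\beta(0)=0$.

\begin{lemma}\label{graph}
For every $\eta>0$ there are $r$ and $C$ such that, for all large $m$, the product $\phi_1\cdots\phi_m$ is $(r,C)$-good with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Let $A_j\in{\rm Sp}(2g,\Z)$ be the matrix of $\phi_j$. Let $E_m$ be the Lagrangian $\{a=0\}$, put $E_{j-1}=A_jE_j$, and let $P_{ij}:E_j\to E_i$ be the restriction of $A_{i+1}\cdots A_j$.

We use three facts on Zariski dense random walks; see \cite{bq}. The Lyapunov exponents are distinct, so that $\lambda_g>0$. In a strongly irreducible representation, the logarithmic growth of the norm of the product, and of the image of any given unit vector, satisfies exponential large deviation bounds, uniformly in the vector. If the representation is also proximal, the direction of the image converges in law to a measure which gives no mass to hyperplanes.

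The least singular value of $P_{ij}$ is at least its volume expansion divided by $\|\wedge^{g-1}(A_{i+1}\cdots A_j)\|$, and $E_j$ is independent of $A_{i+1},\dots,A_j$. Apply the large deviation bounds to the primitive parts of $\wedge^g$ and to the irreducible summands of $\wedge^{g-1}$, and put $\eps=\lambda_g/8$. We find that $\|P_{ij}^{-1}\|\le e^{-4\eps(j-i)}$ except with probability exponentially small in $j-i$. Hence there is $C_0$, independent of $m$, such that with probability at least $1-\eta/2$
\begin{equation}\label{temp}
\|P_{ij}^{-1}\|\le C_0e^{-4\eps(j-i)+\eps j}\qquad(0\le i\le j\le m).
\end{equation}
Indeed, this is automatic when $j$ is bounded or $j-i$ is less than a small multiple of $j$, and the probabilities of failure for the other pairs are summable. By the third fact, applied to the primitive part of $\wedge^g$, the angle between $E_0$ and $\{a=0\}$ is bounded below with probability at least $1-\eta/2$, for large $m$.

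Assume both events, and tensor everything with $\g$. In the splittings $E_j\oplus E_j^\perp$ the maps $A_j$ are triangular. The maps $Q_{ij}$ induced on the second summands are dual to $P_{ij}^{-1}$, so they also satisfy \eqref{temp}. For $x\in E_j$, $y\in E_j^\perp$ and a constant $\kappa\ge1$, define
$$\|x\|_j=\max_{l\ge j}e^{3\eps(l-j)}|P_{jl}^{-1}x|,\qquad
\|y\|_j=\kappa e^{\eps j}\max_{i\le j}e^{3\eps(j-i)}|Q_{ij}y| .$$
Then
$$|x|\le\|x\|_j\le C_0e^{\eps j}|x|,\qquad \kappa e^{\eps j}|y|\le\|y\|_j\le\kappa C_0e^{2\eps j}|y|.$$
In these norms $A_j$ expands the first summand and contracts the second by a factor of at least $e^{3\eps}$. Its off-diagonal part is $O(C_0/\kappa)$. On the box of radius $r_j=r_0e^{-2\eps j}$, the nonlinear part of $\phi_j$ has derivative $O(\kappa C_0r_0)$.

Choose $\kappa$ large and then $r_0$ small. The graph transform of Hadamard and Perron then shows that the image under $\phi_j$ of a 1-Lipschitz graph through $0$ over the $r_j$-ball of $E_j$ contains such a graph over the $r_{j-1}$-ball of $E_{j-1}$. Start with $L$ at $j=m$. We obtain in $\phi_1\cdots\phi_mL$ a graph over a ball of definite size in $E_0$, with Euclidean Lipschitz constant at most $C_0/\kappa$. For large $\kappa$, the bound on the angle makes it a graph over the $a$-coordinates, as required.
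\end{proof}

The next lemma is a form of the path method of Kirk and Klassen \cite{kk}, on which \cite{khoi} is also based.

\begin{lemma}\label{cs}
There is a function $\Phi$, with values in $\R/\Z$, on piecewise $C^1$ loops in $\mathcal R$, which is continuous for the $C^1$ topology and has the following property. Let $\rho\in\phi L\cap\phi'L$, and let a loop go from $\mathbf 1$ to $\rho$ in $\phi L$ and return in $\phi'L$. Then its value under $\Phi$ is the Chern-Simons invariant of $\rho$ on the union of the two corresponding handlebodies.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be a small neighborhood of $\mathcal R$ in $\tilde G^{2g}$. The tautological family of flat bundles on $\Sigma$ minus a disc has boundary holonomy near $1$ over $\mathcal U$. Using its logarithm, we extend the family to a bundle with connection over $\Sigma\times\mathcal U$, flat on the slices over $\mathcal R$. Let $\Phi$ of a loop be the Chern-Simons invariant of the pullback to $\Sigma\times\S^1$. For two nearby loops, the values differ by the integral of a smooth 2-form over a thin annulus in $\mathcal U$. This gives continuity.

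Over each of the two paths, extend the connection to $H\times[0,1]$ so that it is flat on every $H\times\{t\}$. Then the square of the curvature vanishes. At $t=0$ we have the trivial representation and at $t=1$ we have $\rho$. The claim follows from Stokes' theorem, with the appropriate orientation of $\Sigma\times\S^1$.
\end{proof}

Call an element of $\tilde G$ \emph{regular} if it equals $\exp X$ and $\exp$ is a local diffeomorphism at $X$.

\begin{define}
A \emph{seed} is a dense representation $\rho_0:\pi_1M_\psi\to\tilde G$ such that $H^1(M_\psi;\g)=0$ and the fundamental group of each of the two handlebodies has a basis which $\rho_0$ maps to regular elements.
\end{define}

\begin{prop}\label{random}
Let $\rho_0$ be a seed and let $J$ be a neighborhood of $cs(\rho_0)$. With probability tending to $1$, there is a dense representation $\rho:\pi_1M_n\to\tilde G$ with $cs(\rho)\in J$.
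\end{prop}
\begin{proof}
Define $e:\g^g\to L$ by $e(X)=(1,\exp X)$. Every basis of $\pi_1H$ is carried to $b_1,\dots,b_g$ by a diffeomorphism of $H$. So we may assume that
$$\rho_0=e(X_0)=\psi e(Y_0),$$
where $e$ is a local diffeomorphism at $X_0$ and at $Y_0$. Since $\rho_0$ is dense, $\mathcal R$ is a manifold near it. By duality $H^2(M_\psi;\g)=0$. The Mayer-Vietoris sequence then says that $L$ and $\psi L$ are transverse in $\mathcal R$ at $\rho_0$.

Fix $\eta>0$. Take $r$ and $C$ from Lemma \ref{graph}, valid both for our random walk and for the walk with steps $\phi_i^{-1}$. Let $\mathcal T$ be the product of the Dehn twists along the $a_i$, acting by $(a_i,b_i)\mapsto(a_i,b_ia_i)$. If $\phi$ is $(r,C)$-good, then $\mathcal T^N\phi L$ contains the points
$$e_N(X)=\big(\exp(X/N),\ \exp(\beta(X/N))\exp X\big),\qquad |X|\le Nr .$$
As $N\to\infty$, the maps $e_N$ converge to $e$ in $C^1$ on bounded sets, uniformly over all good $\phi$.

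Hence we can fix $N$ so that the following holds. Whenever $u^{-1}$ and $v$ are good, $\mathcal T^Nu^{-1}L$ and $\psi\mathcal T^NvL$ meet at a point $\rho$ close to $\rho_0$. This follows from transversality. The point $\rho$ is a dense representation of the fundamental group of $M_{uwv}$, where
$$w=\mathcal T^{-N}\psi\,\mathcal T^N .$$
The radial paths in the two parametrizations join $\mathbf 1$ to $\rho$. They form a loop which is $C^1$-close to the loop formed by $e(tX_0)$ and $\psi e(tY_0)$. By Lemma \ref{cs}, we have $cs(\rho)\in J$ if $N$ was chosen large enough.

Write $w$ as a word of length $\ell$ in the support of the measure. Consider the multiples $k$ of $\ell$ between $n/4$ and $3n/4$. Let $\xi$ be the number of those for which $\phi_{k+1},\dots,\phi_{k+\ell}$ spell this word. It is a binomial variable whose mean tends to infinity.

Let $\xi'$ count those occurrences for which $(\phi_1\cdots\phi_k)^{-1}$ or $\phi_{k+\ell+1}\cdots\phi_n$ is not good. These two products are independent of the letters of the occurrence. So $\mathbf E\xi'\le2\eta\,\mathbf E\xi$ for large $n$. The required representation exists when $\xi'<\xi$, and
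$$\mathbf P(\xi'\ge\xi)\le\mathbf P(\xi\le\tfrac12\mathbf E\xi)+\mathbf P(\xi'\ge\tfrac12\mathbf E\xi)\le o(1)+4\eta .$$
Since $\eta$ was arbitrary, the proposition follows.
\end{proof}

\section{Applications}

It remains to find seeds. We take them from the Seifert fibered homology spheres $\Sigma(a_1,a_2,a_3)$, whose groups have presentations
$$\langle x_1,x_2,x_3,h\mid h\ \text{central},\ x_i^{a_i}h^{b_i}=x_1x_2x_3=1\rangle .$$
Let $\rho$ be an irreducible representation in $\tilde G$. Write $\rho(x_i)$, up to conjugacy, as the exponential of $2\pi\sqrt{-1}\,{\rm diag}(v_i)$ with $v_i\in\R^3$, the last coordinate belonging to the negative eigenline. Then \cite[Theorem 6.1]{khoi} states that
\begin{equation}\label{seif}
cs(\rho)\equiv\tfrac12a_1a_2a_3\,|v_1+v_2+v_3|^2\mod\Z .
\end{equation}

\begin{lemma}\label{seeds}
In every genus $g\ge2$, the Chern-Simons invariants of seeds are dense in $\R/\Z$.
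\end{lemma}
\begin{proof}
\emph{Step 1. The representations.} Use the Hermitian form ${\rm diag}(1,1,-1)$ and put $\omega=e^{2\pi i/3}$. For small $p,q>0$ let $z=(\sqrt p,\sqrt q,\sqrt{1+p+q})$. Define elements of $\SU$ by
$$x_1(\zeta)=-\zeta-2\langle\zeta,z\rangle z,\qquad x_2={\rm diag}(\omega,\omega^2,1),\qquad x_3=(x_1x_2)^{-1}.$$
Then $x_1^2=x_2^3=1$, and
$${\rm tr}(x_1x_2)=2+2p(1-\omega)+2q(1-\omega^2).$$
The eigenvalues of $x_1x_2$ are close to $-\omega,-\omega^2,1$. So $x_3$ is regular elliptic, with eigenvalues $e^{2\pi i\theta_j}$, where $\theta$ ranges over an open subset of the plane $\theta_1+\theta_2+\theta_3=0$. The group is irreducible, since no coordinate of $z$ vanishes.

Choose $\theta^*$ in this set with $1,\theta_1^*,\theta_2^*$ rationally independent. The Lie algebra of the closure of the group then contains a compact Cartan subalgebra. The proper subalgebras of $\g$ with this property are that subalgebra itself and copies of $\mathfrak u(2)$ and $\mathfrak u(1,1)$, and their normalizers are reducible. So the group is dense. It remains dense for $\theta$ near $\theta^*$.

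Take $\theta=k/r$ near $\theta^*$, with $r$ a large prime and $k\in\Z^3$. We get a dense representation of $\pi_1\Sigma(2,3,r)$ in $\SU$, with $h$ mapped to $1$. It lifts to a representation $\rho_0$ in $\tilde G$, because the manifold is a homology sphere.

\emph{Step 2. They are seeds.} Since $\g$ has no invariant vector, the first cohomology is that of the $(2,3,r)$ triangle group. The conjugacy classes of $x_1,x_2,x_3$ have dimensions $4,6,6$. By Weil's formula \cite{we}, $\dim H^1=4+6+6-2\cdot8=0$.

Take the vertical Heegaard splitting of genus $2$ \cite{bz} in which one handlebody is a neighborhood of the exceptional fibers of orders $3$ and $r$, joined by a horizontal arc. Their cores form a basis, and they map to conjugates of generators of $\langle x_2\rangle$ and $\langle x_3\rangle$. The other handlebody is a neighborhood of the fiber of order $2$ and a horizontal loop around the fiber of order $3$. It has a basis which maps to $x_1,x_2$, and hence one which maps to $x_2,x_1x_2$.

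All four elements are regular elliptic in $G$. The preimage in $\tilde G$ of a compact maximal torus is connected. So each of their lifts is $\exp X$ with $X$ in a Cartan subalgebra, and no root takes a value in $2\pi i\Z$ on $X$. Thus the lifts are regular. Stabilizing the splitting to genus $g$ adds basis elements with image $1$, which is regular too.

\emph{Step 3. The invariants.} In \eqref{seif} we have $v_1+v_2+v_3\equiv v+k/r$ modulo $\Z^3$, where $v=(\frac12,\frac12,0)+(\frac13,\frac23,0)$. Since $6v\in\Z^3$, this gives
$$cs(\rho_0)\equiv3r|v|^2+\frac{3|k|^2}{r}\mod\Z .$$
Replacing $k$ by $k+j(1,-1,0)$ changes this by $6j(k_1-k_2)/r+6j^2/r$. Let $r\to\infty$ and $k/r\to\theta^*$, with $j$ in a fixed finite range. The changes converge to $6j(\theta_1^*-\theta_2^*)$. These are the multiples of an irrational number, so the invariants are dense. Reversing the orientation only changes their signs.
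\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{seeds} there is a seed with $-cs(\rho_0)\in I$. By Proposition \ref{random}, with probability tending to $1$ there is a dense $\rho:\pi_1M_n\to\tilde G$ with $-cs(\rho)\in I$. By Theorem \ref{real}, it is the holonomy of a spherical CR structure inducing the orientation of $M_n$. The holomorphic tangent bundle is trivial, and \eqref{mucs} gives $\mu\in I\bmod\Z$.
\end{proof}

\begin{remark}
The same proof applies to $-M_n$, so both orientations of a random 3-manifold are induced by spherical CR structures. Our structures have dense holonomy, so they are not uniformizations.

The argument uses the hyperbolicity of the action on $H^1(\Sigma;\R)$. It therefore does not apply to random walks on the Torelli group, and we do not know whether Theorem \ref{main} holds for the random homology spheres which they produce.
\end{remark}

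\end{document}
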